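# A power saving in the Choi–Wang area bound, and short curves on minimal surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed three-manifold of positive Ricci curvature. We prove that an embedded minimal surface in $M$ with large first Betti number $b_1$ has area at most $b_1^{1-\varepsilon}$, for some $\varepsilon=\varepsilon(M)>0$. We deduce that the curves of length at most $b_1^{-\varepsilon}$ span its first homology up to codimension about $b_1^{1-\varepsilon}$. This strengthens a theorem of Matthiesen and Siffert, and answers their question whether the linear area bound of Choi and Wang is sharp.

## 1. Introduction

Throughout, $M$ is a closed connected Riemannian three-manifold with $\operatorname{Ric}>0$, and $\Sigma\subset M$ is a closed embedded minimal surface. It need not be orientable or two-sided, and it is connected by [Fr]. We write $|\Sigma|$ for its area, $\mathrm{II}$ for its second fundamental form, and $b_1=\dim H_1(\Sigma;\mathbb Z_2)$. The *$k$-th homology systole* $\operatorname{sys}^h_k(\Sigma)$ is the infimum of all $L$ such that the closed curves of length at most $L$ span a subspace of $H_1(\Sigma;\mathbb Z_2)$ of dimension at least $k$.

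### Previous results

The eigenvalue estimates of Choi–Wang [CW] and Yang–Yau [YY] give (see also [CS])
$$|\Sigma|\le C(1+b_1).\tag{1.1}$$
Refinements of the Choi–Wang estimate, such as [DSS], affect only the constant in (1.1). The recent bounds of Caniato [Ca] for area and genus in terms of the Morse index are also linear.

Matthiesen and Siffert [MS] used Colding–Minicozzi theory to prove that $\operatorname{sys}^h_k(\Sigma)\to0$ as $b_1\to\infty$, for each fixed $k$. Their proof gives no rate. Combining (1.1) with the general systolic inequalities of [BPS] gives only $\operatorname{sys}^h_k\le C\log b_1$. They ask whether (1.1) is sharp, and in particular whether $|\Sigma|=o(b_1)$ in the round $S^3$. I know of no earlier improvement of the growth rate in (1.1), or of their theorem.

### New results

**Theorem A.** *There are $\gamma>0$ and $C$, depending only on $M$, such that*
$$|\Sigma|^{1+\gamma}\le C\int_\Sigma(1+|\mathrm{II}|^2),\qquad\text{and hence}\qquad |\Sigma|\le C(1+b_1)^{1/(1+\gamma)}.$$

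**Theorem B.** *There is $\varepsilon=\varepsilon(M)>0$ such that, if $b_1$ is large enough in terms of $M$, then*
$$\operatorname{sys}^h_k(\Sigma)\le b_1^{-\varepsilon}\qquad\text{for all }k\le b_1-b_1^{1-\varepsilon}.$$

So the decay in [MS] is polynomial, and it holds simultaneously for almost a full homology basis. Theorem A also answers another question in [MS]. The minimal surfaces in spheres that maximize the normalized first eigenvalue have area linear in the genus, so they can be embedded in $S^3$ for only finitely many genera.

Our exponents are small and we do not claim that they are optimal. However, the saving in Theorem A cannot exceed a power. Lawson's surface $\xi_{m,m}\subset S^3$ [La] has genus $m^2$ and contains a $C/m$-dense union of great circles, so its area is at least $cm$ by monotonicity. Also, Theorem B cannot include $k=b_1$: in $\mathbb{RP}^3$, every homology basis of $\Sigma$ contains a curve that is non-contractible in $M$, by [Fr].

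### Method

We compute the Laplacian of a smoothed density ratio $\Theta_r$ of $\Sigma$, and integrate it against $\Theta_r^{\gamma-1}$ over all points and scales. This bounds a positive quantity $\mathcal D\gtrsim\gamma^{-1}|\Sigma|^{1+\gamma}$ by the total curvature plus an error $\mathcal H$ (§3). The error is built from the stress–energy tensor of a height function. We show that it is a small multiple of $\mathcal D$ by freezing the normal at a scale where the density is smaller by a factor $e^{1/\gamma}$ (§§4–5).

The argument borrows ideas from Frankel's comparison of two sheets [Fr], weighted monotonicity formulas [Hu], commutator estimates [CET] and hole filling [Wi]. It does not use lamination theory.

## 2. The smoothed density

**Conventions.** There are two parameters: an integer $N\ge1$, and a number $\gamma>0$ that is small in terms of $M$ and $N$. Constants $C_0$ depend only on $M$. Other constants, including those in $\lesssim$, $\approx$ and $O(\cdot)$, depend only on $M$ in §§2–4 and may also depend on $N$ afterwards. In §§2–5 no constant depends on $\Sigma$, on $\gamma$, or on the scale $r_*$ chosen below.

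Integrals in $x,y,y'$ are over $\Sigma$. The operators $\nabla,\Delta,\operatorname{div}$ are tangential, and $\bar\nabla$ is ambient. We use minimality through the identity $\int\operatorname{div}Y=0$ and the standard monotonicity inequality
$$s^{-2}|\Sigma\cap B(x,s)|\lesssim r^{-2}|\Sigma\cap B(x,r)|\qquad(s\le r\le 1).$$
A dot denotes $r\partial_r$.

Let $d=d(x,y)$ be the distance in $M$. Rescale $M$ so that its injectivity radius exceeds $30$ and $\|\bar\nabla^2(d^2/2)-I\|\le d^2/100$ for $d\le30$. Let $\tilde d$ be a smooth nondecreasing function of $d$ that equals $d$ for $d\le10$ and is constant for $d\ge20$. For $x,y\in\Sigma$ and $0<r\le1$ put
$$\rho=\rho_r=(r^2+\tilde d^{\,2})^{1/2},\quad K=r^6\rho^{-8},\quad S_r(x)=\int\rho^{-8}dy,\quad\Theta=r^6S_r,\quad\lambda=\log\Theta .$$
Write $\mathbb E=\mathbb E_r$ and $\mathbb P_r$ for expectation and probability under the measure $K\,dy/\Theta$ centred at $x$.

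For $d<30$, let $X=\bar\nabla_y(d^2/2)$, and extend vectors at $x$ by radial parallel transport. Let $e$ be the extension of a unit normal $\nu_x$. Let $\nu=\nu_y$ be a unit normal at $y$, and put $P=I-\nu\otimes\nu$ and $z=X\cdot\nu$. Set
$$\theta=|Pe|,\quad \zeta=|z|/\rho\quad\text{if }d\le1,\qquad \theta=\zeta=0\quad\text{if }d>1,$$
$$\vartheta=\theta+\rho,\qquad h^2=\vartheta(\vartheta+\zeta),\qquad g=\mathbb E[h^2/\rho].$$
These do not depend on the signs of the normals, and $\vartheta,h\lesssim1$.

The function $\rho_r(x,\cdot)$ changes by a bounded factor if $r$ does, or if $x$ moves by $O(r)$. If $q\subset\Sigma$ has diameter $O(r)$ in $M$, then $S_r\gtrsim|q|r^{-8}$ on $q$, so
$$\int_q\frac{dx}{S_r(x)}\lesssim r^8.\tag{2.1}$$
A ball of radius $R\geq r$ is covered by $O((R/r)^3)$ such sets. We also have
$$\mathbb P_s(\rho>u)\le16\,S_u/S_s\qquad(s\le u\le1).\tag{2.2}$$

**Lemma 1.** *We have*
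$$7.92\,\mathbb E\zeta^2-r^2\le\dot\lambda\le8\,\mathbb E\zeta^2+C\,\mathbb E\rho^2,$$
$$|\nabla\lambda|\le8\,\mathbb E[\theta\zeta/\rho]+C\,\mathbb E\rho,\qquad|\nabla\lambda|+|\nabla\dot\lambda|\lesssim g.$$

*Proof.* Note that $\dot K=K(6-8r^2/\rho^2)$. Let $\varphi=(1-d^2/100)_+$. Using $\operatorname{div}X\ge2-d^2/50$, we get for $d<10$
$$\dot K+\operatorname{div}_y(\varphi KX)\ge8\varphi K\frac{z^2}{\rho^2}+(1-\varphi)\dot K-\frac{Kd^2}{25}\ge7.92K\zeta^2-r^2K.$$
For $d\ge10$ we have $\dot K>0$. Integrating in $y$ gives the lower bound on $\dot\lambda$.

In the rest of this proof and in §3, vector fields are cut off between $d=1$ and $d=2$. The region $d>1$ contributes $O(K)$ to each integrand. This is absorbed in the error terms, since $\rho\ge1$ there.

The upper bound on $\dot\lambda$ follows from $\dot K+\operatorname{div}_y(KX)=8K\zeta^2+O(K\rho^2)$. Next, if $F=k(d^2/2)$ and $u\in T_x\Sigma$ is a unit vector, then
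$$u\cdot\nabla_xF+\operatorname{div}_y(Fu)=-k'z\,(\nu\cdot u)+O(d|F|),\qquad|\nu\cdot u|\le\theta.\tag{2.3}$$
Taking $F=K$ and $F=\dot K$ gives the gradient bounds. ∎

Since $\Sigma$ is compact and embedded, $\Theta_r\to\pi/3$ uniformly as $r\to0$, and $\theta\le(1+|\mathrm{II}(x)|)\,d$ for small $d$. So there is $r_*\in(0,1)$, depending on $\Sigma$, such that
$$\Theta_r(x)\approx1,\qquad\mathbb E_r[\vartheta^2/\rho^2]\lesssim1+|\mathrm{II}(x)|^2\qquad(r\le r_*).\tag{2.4}$$
Lemma 1 and the definitions give
$$1\lesssim\Theta_s\lesssim\Theta_r\le(r/s)^6\Theta_s\quad(s\le r),\qquad\Theta_1\approx|\Sigma|.\tag{2.5}$$

Define the *level* $\ell$ and the *weight* $W$ by
$$\ell_r(x)=\lambda_r(x)+r^2+\min\{0,\log(r/r_*)\},\qquad W=e^{\gamma\ell}.$$
Then $7.92\,\mathbb E\zeta^2<\dot\ell\le9$, and $\ell_r\to-\infty$ as $r\to0$. Also $W\lesssim|\Sigma|^\gamma$, and $W\approx\Theta^\gamma$ for $r\ge r_*/4$. The central quantities are
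$$D_r(x)=\mathbb E\Big[\frac{h^4+\dot\ell\,\vartheta^2}{\rho^2}\Big],\qquad\mathcal D=\int_0^1\!\!\int W D\,dx\,\frac{dr}r .$$
By (2.4), the range $r\le r_*$ contributes $O\big(\gamma^{-1}\int(1+|\mathrm{II}|^2)\big)$ to $\mathcal D$. In particular $\mathcal D<\infty$. We have $g^2\le D$. Finally $D\ge\dot\ell$, so $\mathcal D\ge\gamma^{-1}\int W_1\,dx$, which gives
$$|\Sigma|^{1+\gamma}\lesssim\gamma\mathcal D.\tag{2.6}$$

## 3. The basic inequality

For unit vectors $e,\nu$, with $P=I-\nu\otimes\nu$ and $\theta=|Pe|$, define
$$\chi=(1-\theta^2)^N,\qquad T(e,\nu)=Pe\otimes Pe-(1-\tfrac\chi2)\,\theta^2P.$$
Writing $:$ for the inner product of matrices, set
$$\mathcal H=\int_{r_*}^1\!\int\Theta^{\gamma-1}\int_{d\le1}\bar\nabla_y^2K:T(e,\nu)\,dy\,dx\,\frac{dr}r .$$

**Proposition 2.** $\displaystyle\mathcal D\le C_0|\mathcal H|+C_0\gamma^{-1}\int(1+|\mathrm{II}|^2).$

*Proof.* **Step 1: the Laplacian of $\Theta$.** Write $K=k(d^2/2)$ and $G=K/\rho^2$, so that $k'=-8G$ and $k''=80G/\rho^2$. Put
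$$z'=X\cdot e,\qquad Y=k'(X-2z'e),\qquad\mathcal K=k'I+k''X\otimes X.$$

We use the standard Jacobi field expansions in the radially parallel frame, with curvature evaluated at $x$. The ambient Hessians of $d^2/2$ in $x$ and in $y$ both equal $I-\frac13R(\cdot,X)X+O(d^3)$. Moreover,
$$\bar\nabla z'=e+O(d^2),\qquad\bar\nabla_ue=-\tfrac12R(u,X)e+O(d^2|u|).$$
Thus $\operatorname{div}e=-\frac12\operatorname{Ric}(X,e)+O(d\vartheta)$. Up to errors $O(K\vartheta)$, it follows that
$$\Delta_xK=k''(d^2-z'^2)+k'\operatorname{div}_yX,$$
$$\operatorname{div}_yY=k''(d^2-z^2-2z'\,Pe\cdot X)+k'\big(\operatorname{div}_yX-2\theta^2+z'\operatorname{Ric}(X,e)\big).$$
Since $Pe\cdot X=z'-(e\cdot\nu)z$, subtracting gives
$$\Delta_xK-\operatorname{div}_yY=\mathcal K:(\theta^2\nu\otimes\nu+Pe\otimes Pe)-k'z'\operatorname{Ric}(X,e)+O(K\vartheta).$$

Write $\operatorname{Ric}(X,e)=z'\operatorname{Ric}(e,e)+X\cdot u$, with $u\perp e$ radially parallel. Then
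$$k'z'\,X\cdot u=\operatorname{div}_y(Kz'u)+O(K\vartheta),\qquad -k'z'^2=8K\zeta^2+O(K\vartheta).$$
For the first term, we use $\mathcal K=\bar\nabla_y^2K+O(K)$ and the identities
$$\theta^2\nu\otimes\nu+Pe\otimes Pe=T+\theta^2\big((1-\tfrac\chi2)I+\tfrac\chi2\,\nu\otimes\nu\big),$$
$$\operatorname{tr}\mathcal K=8\dot G+8G,\qquad\mathcal K(\nu,\nu)=(80\zeta^2-8)G.$$
Define the nonnegative quantities
$$Q=4\int(2-\chi)\theta^2G\,dy,\qquad Z=\mathbb E\Big[\frac{\theta^2}{\rho^2}\big(8(1-\chi)+40\chi\zeta^2\big)\Big].$$
Integrating in $y$, we obtain
$$\Delta\Theta=\dot Q+\Theta\big(Z+8\operatorname{Ric}(e,e)\,\mathbb E\zeta^2+O(\mathbb E\vartheta)\big)+\int_{d\le1}\bar\nabla_y^2K:T\,dy.$$

**Step 2: integration.** Multiply by $\Theta^{\gamma-1}$, integrate over $\Sigma\times[r_*,1]$ against $dx\,dr/r$, and integrate by parts in $x$ and in $r$. The boundary term at $r=1$ has a favourable sign, and the one at $r_*$ is bounded by (2.4). Hence
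$$\begin{aligned}\int_{r_*}^1\!\int\Theta^\gamma\Big(Z+(1-\gamma)\Big(\frac{\dot\lambda Q}\Theta-|\nabla\lambda|^2\Big)+8\operatorname{Ric}(e,e)\,\mathbb E\zeta^2-C\,\mathbb E\vartheta\Big)dx\frac{dr}r\\ \le|\mathcal H|+C\int(1+|\mathrm{II}|^2).\end{aligned}\tag{3.1}$$

**Step 3: absorbing the gradient.** Let $a=\dot\ell/7.92>\mathbb E\zeta^2$ and
$$\varpi=\chi\,(\tfrac54\zeta^2+a)+(1-\chi)(\tfrac14+2a).$$
Since $\dot\lambda=\dot\ell-2r^2$ for $r>r_*$, we have
$$Z+\dot\lambda Q/\Theta\ge31.68\,\mathbb E[\varpi\theta^2/\rho^2]-C\,\mathbb E\vartheta .$$

Both $\zeta^2/(\frac54\zeta^2+a)$ and $\zeta^2/(\frac14+2a)$ are at most $\frac{\zeta^2}{3a}+\frac3{20}$. The first bound is the inequality $100p^2-115p+36\ge0$ for $p=\zeta^2/a$. The second follows from $\zeta\le1$ and $72a^2-71a+20\ge0$. Both quadratics have negative discriminant. Therefore $\mathbb E[\zeta^2/\varpi]\le\frac{29}{60}$. Lemma 1 and Cauchy–Schwarz now give
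$$|\nabla\lambda|^2\le65\,(\mathbb E[\theta\zeta/\rho])^2+C\,\mathbb E\vartheta\le31.5\,\mathbb E[\varpi\theta^2/\rho^2]+C\,\mathbb E\vartheta.$$

Since $1-\chi\ge\theta^2$, we have $\varpi\gtrsim\theta^2+\zeta^2+\dot\ell$, uniformly in $N$. With the upper bound on $\dot\lambda$, this gives
$$D\lesssim\mathbb E[\varpi\theta^2/\rho^2]+\mathbb E\zeta^2+\mathbb E\vartheta .$$
Because $\operatorname{Ric}>0$, the integrand in (3.1) is therefore at least $\Theta^\gamma(D/C-C\,\mathbb E\vartheta)$.

Finally, integrating first in $x$ and using (2.1) gives $\int\mathbb E_r\rho^{2/3}dx\lesssim r^{2/3}|\Sigma|$. By Hölder's inequality and (2.6),
$$\iint W\,\mathbb E\vartheta\,dx\frac{dr}r\le\mathcal D^{1/4}\Big(\iint W\,\mathbb E\rho^{2/3}dx\frac{dr}r\Big)^{3/4}\lesssim\gamma^{3/4}\mathcal D .$$
For small $\gamma$ this term is absorbed. Adding the contribution of $r\le r_*$ completes the proof. ∎

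The next two sections prove the following estimate.

**Proposition 3.** $|\mathcal H|\le(C_0N^{-1/2}+C\gamma^{1/5})\,\mathcal D$.

## 4. Localization

### 4.1. Balls and weights

For each dyadic $\delta\le1/8$, choose a maximal subset of $\Sigma$ that is $\delta/2$-separated in $M$. Let $\mathcal B_\delta$ be the family of sets $B=\Sigma\cap B(p,\delta)$ centred at its points. The dilates $3B$ have bounded overlap. Fix a subordinate smooth partition of unity $\phi_B$ on $\Sigma$, with $|\nabla\phi_B|\lesssim1/\delta$.

Sums over $B$ run over all these balls with $r_*\le\delta\le1/8$, and $\delta$ always denotes the radius of $B$. Let $\Theta_B,\ell_B,W_B$ be the values of $\Theta,\ell,W$ at $(p,\delta)$, and put
$$\omega=\frac{|3B|}{\delta^2\Theta_B}\lesssim1.$$
When $\omega$ is small, $\Theta_B$ comes mostly from distant parts of $\Sigma$. We distinguish two types of ball and attach three numbers to each.

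| | condition | $\mu_B$ | $L_B$ | $c_B$ |
|---|---|---|---|---|
| type I | $\omega\ge\gamma^3$ | $\omega\log(2+1/\omega)$ | $L:=\log(1/\gamma)$ | $0$ |
| type II | $\omega<\gamma^3$ | $\omega/\gamma$ | $\gamma^2$ | $\gamma^{-3}\omega\,\Theta_B\delta^{-6}$ |

For $y\in2B$ and $s\le\delta$, define a localized expectation, of total mass at most one, by
$$S^B_s(y)=c_B+\int_{3B}\rho_s(y,y')^{-8}dy',\qquad\mathbb E^B_s[F]=\frac1{S_s^B(y)}\int_{3B}F\,\rho_s(y,y')^{-8}dy'.$$
Estimate (2.1) also holds for $S^B$, when $q\subset 2B$.

**From now on, expectations are centred at $y$ and taken in the variable $y'$.** Inside them, $\rho$, $\vartheta$, $h$ and $f:=\vartheta/\rho$ refer to the pair $(y,y')$.

On $2B\times[r_*,\delta]$ define the measure
$$dm_B=\Theta_r(x)^{\gamma-1}r^6\delta^{-8}\,dx\,\frac{dr}r.$$
For $x\in2B$ and $y\in3B$, with $\theta$ and $z$ referring to the pair $(x,y)$, put
$$h_B(x,y)^2=(\theta+\delta)\Big(\theta+\delta+\frac{|z|}\delta\Big),\qquad H_B(y)^4=\frac1{\mu_BW_B}\int h_B^4\,dm_B,$$
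$$\mathsf a_B=\frac{\mu_BW_B}{\delta^2}\int_{3B}H_B^4\,dy.$$

**Lemma 4.**

1. *The mass of $m_B$ is $\lesssim\mu_BW_B$. Hence $H_B\lesssim1$, and $\int h_B^j\,dm_B\lesssim\mu_BW_BH_B^j$ for $1\le j\le4$.*
2. *We have $\mu_B\lesssim\min(1,L_B)$, and $\mu_B\,\mathbb E_s^BF\lesssim L_B\,\mathbb E_s[1_{3B}F]$ for $F\ge0$.*
3. *$\sum_B\mathsf a_B\lesssim\mathcal D$.*
4. *If $B$ has type II, then $\dot\ell\ge1$ on $2B\times[\delta/4,\delta/2]$. Moreover,*
$$\sum_{\text{type II}}\delta^{-2}\iint_{3B}(\theta(x,y)+\delta)^2\,dy\,dm_B\le C_0\mathcal D.$$

*Proof.* (1) By (2.1) and (2.5), the $r$-marginal of $m_B$ is at most
$$CW_B\min\{(r/\delta)^5,\ \omega\,(r/\delta)^{6\gamma}\}\,\frac{dr}r.$$
Integrating gives the mass bound for both types. The remaining claims follow from $h_B\lesssim1$ and Hölder's inequality.

(2) The first claim is clear. For $y\in2B$, the complement of $3B$ contributes $\lesssim\Theta_B\delta^{-6}=|3B|\delta^{-8}/\omega$ to $S_s(y)$, while $3B$ contributes $\gtrsim|3B|\delta^{-8}$. So $S_s\lesssim S_s^B/\omega$ for type I, and $S_s\lesssim\gamma^3S_s^B/\omega$ for type II.

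(3) For the pairs $(x,y)$ in question, $\rho_r\le7\delta$ and $h_B\lesssim(\delta/\rho)h$. Thus $\sum_\delta\delta^{-10}h_B^4\lesssim\rho^{-10}h^4$. Now use bounded overlap.

(4) We have $\dot\lambda=6-8\,\mathbb E[r^2/\rho^2]$. On $2B\times[\delta/4,\delta/2]$ we have $\mathbb P_r(3B)\lesssim\omega$, and $r^2/\rho^2\le1/5$ outside $3B$. This gives $\dot\ell\ge1$.

For $x\in2B$, the function $F(r)=r^6\Theta_r(x)^{\gamma-1}$ satisfies $6F=\dot F+(1-\gamma)\dot\lambda F$. Hence
$$6\int_{r_*}^\delta F\frac{dr}r\le F(\delta)+\int_{r_*}^\delta F\dot\ell\,\frac{dr}r\lesssim\int_{r_*/4}^\delta F\dot\ell\,\frac{dr}r.$$
Now sum as in (3), using $\sum_\delta\delta^{-10}(\theta+\delta)^2\lesssim\rho^{-10}\vartheta^2$. ∎

### 4.2. Good levels

For $l\in\mathbb R$ let
$$I_l(y)=\{s\le1:\ l-1\le\ell_s(y)\le l\},\qquad J_l(y)^2=\int_{I_l(y)}D_s(y)\,\frac{ds}s.$$
Then $\int_{\mathbb R}e^{\gamma l}\int J_l^2\,dy\,dl\lesssim\mathcal D$. By averaging, there is a progression $\mathcal L=l_0+\gamma^{-1}\mathbb Z$ with
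$$\sum_{l\in\mathcal L}e^{\gamma l}\int J_l^2\,dy\lesssim\gamma\mathcal D.\tag{4.1}$$
This factor $\gamma$ is the main source of smallness.

Let $l_B\in\mathcal L$ satisfy $\ell_B-2/\gamma<l_B\le\ell_B-1/\gamma$, so that $W_B\approx e^{\gamma l_B}$. For $y\in B$ write $I=I_{l_B}(y)$. Since $\ell_\delta(y)=\ell_B+O(1)$ and $\dot\ell\le9$, we have
$$I\subset(0,\sigma\delta],\qquad\sigma:=e^{-1/(10\gamma)}.\tag{4.2}$$
The first assertion of Lemma 4(4) shows that, for all $y$ and $l$,
$$\#\{B\ni y\text{ of type II}:\ l_B=l\}\lesssim1/\gamma.\tag{4.3}$$

### 4.3. A finer partition of unity

Fix a smooth probability density $\pi_0$ supported in $[-1,0]$. Put $\pi_s(y)=\pi_0(\ell_s(y)-l_B)\,\dot\ell_s(y)$, so that $\int\pi_s\,ds/s=1$ on $B$. For $y'\in3B$ define
$$\eta_{s,y'}(y)=\phi_B(y)\,\pi_s(y)\frac{\rho_s(y,y')^{-8}}{S^B_s(y)},\qquad U=\phi_B\int\pi_s\frac{c_B}{S_s^B}\frac{ds}s.$$
Then $U=0$ for type I, and in both cases
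$$\phi_B=U+\iint_{3B}\eta_{s,y'}\,dy'\,\frac{ds}s.\tag{4.4}$$

On $B$ we have $|\nabla\log S_s^B|\lesssim\delta^{-1}+\mathbb E_s^Bf$. To see this, split the integral defining $S^B_s$ using a cutoff that equals $1$ on $2B$ and is supported in $3B$. Apply (2.3) to the inner part. Differentiate the outer part directly, using $\rho\ge\delta$ there.

Lemma 1 gives $|\nabla\pi_s|\lesssim1_I\,g$. Consequently
$$\frac\eta\delta+|\nabla\eta|\lesssim1_B(y)\,1_I(s)\,\Gamma\,\frac{\rho_s^{-8}}{S_s^B},\qquad\Gamma:=\dot\ell\,\Big(\frac1\rho+\mathbb E^B_sf\Big)+g\lesssim\frac1s,\tag{4.5}$$
and
$$\tilde U:=\frac U\delta+|\nabla U|\le \frac{C_0}\delta+C_0V_B,\qquad\int_I\mathbb E_s^B[\Gamma\vartheta]\frac{ds}s\lesssim V_B,\tag{4.6}$$
where
$$V_B(y)=\int_I\Big(\dot\ell\,\mathbb E_s^Bf+g\,\mathbb E_s^B\vartheta+g\,\frac{c_B}{S_s^B}\Big)\frac{ds}s.$$
We also have $\tilde U\lesssim\int_0^{\sigma\delta}(c_B/S_s^B)\,s^{-2}ds$. Since $\int_Bdy/S^B_s\lesssim s^5\delta^3$ by (2.1), this gives
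$$\int_B\tilde U\,dy\lesssim\gamma^{-3}\sigma^4\,\frac{|3B|}\delta\le\gamma\,\frac{|3B|}\delta.\tag{4.7}$$

**Lemma 5.** *On $B$ we have $\sqrt{\mu_B}\,V_B\lesssim\sqrt{L_B}\,J$, where $J=J_{l_B}(y)$.*

*Proof.* Lemma 4(2) gives $\mu_B(\mathbb E^B_sf)^2\lesssim L_B\,\mathbb E_sf^2$. Since $\int_I\dot\ell\,ds/s=1$, Cauchy–Schwarz bounds the first term of $V_B$ as required. As $\mu_B\lesssim L_B$, it remains to show
$$\int_Ig\,\Big(\mathbb E_s^B\vartheta+\frac{c_B}{S_s^B}\Big)\frac{ds}s\lesssim J.$$

Let $\tau=\max I$ and $R=\min(\tau,1/J)$, and let $c>0$ be a small constant. The factor in parentheses is bounded, and $g\lesssim\min(D_s^{1/2},1/s)$. So the range $s\ge cR$ contributes $O(J)$: use the first bound on $g$ if $R=\tau$, and the second if $R=1/J$.

Now let $s\in I$ with $s\le cR$. For $s\le u\le\tau$ we have $\lambda_u\le\lambda_s+1$, so (2.2) gives $\mathbb P_s(\rho>u)\lesssim(s/u)^6$. Taking $u=\tau$ gives $\mathbb P_s(3B)\ge1/2$. Hence $\mathbb E_s^B\le2\mathbb E_s$ on nonnegative functions, and
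$$S_s^B\ge S_s/2\gtrsim(\tau/s)^6S_\tau\gtrsim(\tau/s)^6c_B.$$
Taking $u=\sqrt{sR}$ and using $\mathbb E_s[\vartheta1_{\rho\le u}]\le(u^2D_s)^{1/4}$, we obtain
$$\mathbb E_s^B\vartheta+c_B/S_s^B\lesssim(sR\,D_s)^{1/4}+(s/R)^3.$$
By Hölder's inequality, the range $s\le cR$ contributes $\lesssim J^{3/2}R^{1/2}+J\lesssim J$. ∎

## 5. Proof of Proposition 3

### 5.1. Reduction to balls

Using a smooth dyadic partition of unity in $\rho$, write $K=\sum_\delta K^\delta$, with $K^\delta$ supported in $\{\delta/4\le\rho\le\delta\}$. The derivatives of $K^\delta$ of order $j$ are $O(r^6\delta^{-8-j})$. By (2.1) and (2.6), the terms with $\delta>1/8$ contribute $O(|\Sigma|^{1+\gamma})=O(\gamma\mathcal D)$ to $\mathcal H$.

For each $B$, trivialize $TM$ over $B(p,10\delta)$ by a radially parallel orthonormal frame $E_1,E_2,E_3$. Constant unit fields $u$ then satisfy $|\bar\nabla u|\lesssim\delta$ and $|\bar\nabla^2u|\lesssim1$. Parallel transport between two points of $3B$ differs from the identity by $O(\delta d)$. From now on, $e$ denotes the constant field equal to $\nu_x$ at $x$.

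For $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ compactly supported in $B$, put
$$\mathcal T(\Phi,e)=\sum_i\int\nabla\Phi_i\cdot T(e,\nu)E_i\,dy.$$
Let $\psi=\bar\nabla_yK^\delta$, and insert $\sum_{B\in\mathcal B_\delta}\phi_B=1$. Since $T$ vanishes to second order at $e=\pm\nu$, passing to the frames costs at most a constant times
$$\sum_B\int_B\!\int h_B\,dm_B\,dy\lesssim\Big(\sum_B\mathsf a_B\Big)^{1/4}\Big(|\Sigma|^\gamma\sum_B|B|\delta^{2/3}\Big)^{3/4}\lesssim\gamma^{3/4}\mathcal D.\tag{5.1}$$
Therefore
$$\mathcal H=\sum_B\int_{r_*}^\delta\!\int_{2B}\Theta^{\gamma-1}\,\mathcal T(\phi_B\psi,e)\,dx\frac{dr}r+O(\gamma^{3/4}\mathcal D).\tag{5.2}$$

### 5.2. Freezing the normal

For unit vectors $e,n,\nu\in\mathbb R^3$, write
$$\alpha=|e\times n|,\qquad t=|\nu\times n|,\qquad\nu^n=\operatorname{sgn}(\nu\cdot n)\,\nu.$$

**Lemma 6.** *There are a matrix $\Lambda$ and a vector $\beta$, depending only on $e$ and $n$, with $|\Lambda|+|\beta|\lesssim\alpha$, such that for all unit vectors $\nu$ and $u$,*
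$$T(e,\nu)u=P\Lambda u+(\beta\cdot u)\,\nu^n\times n+O\big(t^2+t\alpha^3+t\alpha^2|u\cdot n|\big).$$

*Proof.* We may assume $t\le1/2$, and, changing the sign of $\nu$, that $\nu=n+v+O(t^2)$ with $v\perp n$. Write $e=cn+w$ with $w\perp n$, so $|w|=\alpha$.

We have $T=T_0-\frac12(1-\chi)\theta^2P$, where $T_0=Pe\otimes Pe-\frac12\theta^2P$. The scalar $(1-\chi)\theta^2$ vanishes to fourth order at $\nu=\pm e$. So it differs from its value at $\nu=n$ by $O(t\alpha^3+t^2)$, and it suffices to treat $T_0$.

Up to $O(t^2)$,
$$Pe=w-cv-(v\cdot w)n,\quad\theta^2=\alpha^2-2c\,v\cdot w,\quad Pn=-v,\quad\nu\times n=v\times n.$$
The vector $T_0(e,\nu)u-PT_0(e,n)u$ is $O(t)$ and orthogonal to $\nu$, so its $n$-component is $O(t^2)$. Put $u'=u-(u\cdot n)n$. Up to $O(t^2)$, the component of this vector orthogonal to $n$ is
$$-c(w\cdot u)v-c\big[(v\cdot u')w-(v\cdot w)u'\big]+(u\cdot n)\big(\tfrac12\alpha^2v-(v\cdot w)w\big).$$
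The first term is $c(w\cdot u)Pn+O(t^2)$. The square bracket equals $\det(n,w,u)\,v\times n$. The last term is $O(t\alpha^2|u\cdot n|)$. ∎

Insert (4.4) into (5.2). To the term with $\Phi=\eta_{s,y'}\psi$, apply Lemma 6 with $n=\nu_{y'}$. In this situation
$$t\lesssim\vartheta:=\vartheta(y,y'),\qquad\alpha\lesssim\theta(x,y)+\delta+t,\qquad\alpha\lesssim h_B(x,y').$$
Since $\psi$ is a multiple of $X$, and $\nabla(X\cdot n)=Pn+O(\delta^2)$, we have
$$|\psi|+\delta|\nabla\psi|\lesssim r^6\delta^{-9},\qquad|\psi\cdot n|+\delta|\nabla(\psi\cdot n)|\lesssim r^6\delta^{-9}\Big(\frac{|z(x,y)|}\delta+t+\delta\Big).$$
By (4.5), the remainder in Lemma 6 therefore produces an integrand bounded by a constant times
$$r^6\delta^{-9}\,1_B1_I\,\Gamma\,\frac{\rho_s^{-8}}{S_s^B}\,\big(h_B(x,y)^3\vartheta+\vartheta^2\big).$$
By Lemma 4(1) and (4.6), its total contribution to $\mathcal H$ is $O(\mathcal E_1+\mathcal E_2)$, where
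$$\mathcal E_1=\sum_B\frac{\mu_BW_B}\delta\int_BH_B^3V_B\,dy,\qquad\mathcal E_2=\sum_B\frac{\mu_BW_B}\delta\int_B\int_I\mathbb E_s^B[\Gamma\vartheta^2]\,\frac{ds}s\,dy.$$

By minimality, the term $P\Lambda u$ contributes
$$O\Big(\delta\alpha\int|\Phi|\,dy\Big)\tag{5.3}$$
to $\mathcal T(\Phi,e)$. We have $\alpha\lesssim h_B(x,y)+\vartheta$ and $\vartheta\le\vartheta^2/(\rho_s\delta)$. So by (5.1), errors of the form (5.3) contribute $O(\gamma^{3/4}\mathcal D+\mathcal E_2)$ in total.

It remains to estimate $\mathcal E_1$, $\mathcal E_2$, the terms containing $\nu^n\times n$, and the terms containing $U$.

### 5.3. The term $\mathcal E_1$

Fix $y$ and $l\in\mathcal L$, and consider the balls $B\ni y$ with $l_B=l$. There are boundedly many of each radius. Summing over them, put $F=F_l(y)=(\sum\mu_BH_B^4/\delta^2)^{1/2}$. Lemma 4(3) gives
$$\sum_{l\in\mathcal L}e^{\gamma l}\int F_l^2\,dy\lesssim\mathcal D.$$

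For type I we have $\gamma^3\lesssim\mu_B\lesssim1$ and $H_B\lesssim1$. Thus $\sqrt{\mu_B}H_B^3\lesssim\mu_B^{-1/12}(\mu_BH_B^4)^{7/12}$, and
$$\sum_{\text{type I}}\frac{\sqrt{\mu_B}H_B^3}\delta\lesssim\gamma^{-1/4}\sum_\delta\frac{\min\{1,(\delta F)^{7/6}\}}\delta\lesssim\gamma^{-1/4}F.$$
For type II, the corresponding sum is $\lesssim\gamma^{-1/2}F$, by (4.3) and Cauchy–Schwarz, and there $\sqrt{L_B}=\gamma$. Lemma 5 and (4.1) now give
$$\mathcal E_1\lesssim\gamma^{-1/4}L^{1/2}\sum_{l\in\mathcal L}e^{\gamma l}\int F_lJ_l\,dy\lesssim\gamma^{1/4}L^{1/2}\mathcal D.\tag{5.4}$$

### 5.4. The term $\mathcal E_2$

Fix $y$, $l$ and $s\in I_l(y)$. Among the balls $B\ni y$, dilates $3B$ of different radii are nested. So these dilates form boundedly many nested chains. Define
$$f^*(y')=\sup\{\mathbb E_s[f\mid3B]:\ y\in B,\ y'\in3B\}.$$
Doob's maximal inequality, applied to each chain, gives $\mathbb E_s(f^*)^2\lesssim\mathbb E_sf^2$.

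For $y'\in3B$ we have $\mathbb E^B_sf\le f^*(y')$ and $\delta\gtrsim\rho$. Applying Lemma 4(2) and summing the geometric series in $\delta$, we get
$$\sum_{B\ni y,\ l_B=l}\frac{\mu_B}\delta\,\mathbb E_s^B[\Gamma\vartheta^2]\lesssim L\Big(\dot\ell\,\mathbb E_s[f^2+ff^*]+g\,\mathbb E_s[\vartheta^2/\rho]\Big)\lesssim L\,D_s(y).$$
By (4.1),
$$\mathcal E_2\lesssim\gamma L\,\mathcal D.\tag{5.5}$$

### 5.5. The terms containing $\nu^n\times n$

These are the integrals
$$\mathcal W=\int\nabla\varphi\cdot(\nu^n\times n)\,dy,\qquad\varphi=\eta_{s,y'}\,\beta\cdot\psi.$$
By (4.5),
$$|\varphi|+s|\nabla\varphi|\lesssim h_B(x,y')\,r^6\delta^{-9}\,1_B1_I\,\rho_s^{-8}/S_s^B.$$
If $\nu^n$ were continuous, Stokes' theorem would apply. We repair the sign one scale at a time.

**Telescoping.** For dyadic $u\le\sigma\delta$, call $q\in\mathcal B_u$ a *cell* if it meets $B$. Cells lie in $2B$. Let $n_q$ be a unit vector minimizing $\int_q|\nu\times n_q|^4$, and let
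$$Z_u=\bigcup_{\text{cells }q\in\mathcal B_u}\{y\in q:\ |\nu_y\times n_q|\ge\tfrac12\}.$$
Since $\Sigma$ is smooth and embedded, $Z_u$ is empty for small $u$.

Let $u_1>u_2>\cdots$ be the dyadic numbers not exceeding $s$. For a sequence of cells $\mathbf q=(q_1,\dots,q_j)$ with $q_i\in\mathcal B_{u_i}$, put $\varphi_{\mathbf q}=\varphi\,\phi_{q_1}\cdots\phi_{q_j}$. Starting from $n_\emptyset=n$, choose $n_{\mathbf q}=\pm n_{q_j}$ so that $n_{\mathbf q}\cdot n_{\mathbf q^-}\ge0$, where $\mathbf q^-=(q_1,\dots,q_{j-1})$. Summing over sequences of length $j$, define
$$\mathcal W_j=\sum_{\mathbf q}\int\nabla\varphi_{\mathbf q}\cdot(\nu^{n_{\mathbf q}}\times n)\,dy.$$

Then $\mathcal W_0=\mathcal W$. For large $j$, each $\nu^{n_{\mathbf q}}$ is a continuous unit normal on $q_j$. Stokes' theorem and $|dn^\flat|\lesssim\delta$ then give $|\mathcal W_j|\lesssim\delta\int|\varphi|$, which is an error of the form (5.3).

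For the increments, we have
$$\mathcal W_j-\mathcal W_{j-1}=\sum_{\mathbf q}\int\nabla\varphi_{\mathbf q}\cdot\big((\nu^{n_{\mathbf q}}-\nu^{n_{\mathbf q^-}})\times n\big)dy,\qquad\sum_{\mathbf q}|\nabla\varphi_{\mathbf q}|\lesssim\frac{|\varphi|+s|\nabla\varphi|}{u_j}.$$
The two signed normals agree wherever the normal line is within $30^\circ$ of both reference lines. So the integrand is supported in $Z_{u_j}\cup Z_{u_{j-1}}$ for $j\ge2$, and in $Z_{u_1}\cup\{t\ge\frac12\}$ for $j=1$. Also $1_{t\ge1/2}\lesssim\vartheta^4$. Apart from (5.3), the total contribution to $\mathcal H$ is therefore $O(\mathcal E_3)$, where
$$\mathcal E_3=\sum_B\frac{\mu_BW_B}\delta\int_0^{\sigma\delta}\!\int_B\mathbb E_s^B\Big[H_B(y')\Big(\frac{\vartheta^4}s+\sum_{u\le s}\frac{1_{Z_u}(y)}u\Big)\Big]dy\,\frac{ds}s.$$

**Two auxiliary bounds.** Define $R_s(y)\geq s$ by $R_s^{-2}=\mathbb E_s^B[\rho^{-2}]$. We claim that
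$$\int_{Z_u}R_u^{-2}\,dy\lesssim\int_{2B}\mathbb E_u^B[\vartheta^4/\rho^2]\,dy,\tag{5.6}$$
$$R_u^6S_u^B\lesssim R_s^6S_s^B\quad\text{on }B,\qquad u\le s\le\delta.\tag{5.7}$$

For (5.6), the choice of $n_q$ shows that the part of $Z_u$ coming from $q$ has area at most $16\int_q|\nu_y\times\nu_{y'}|^4dy$, for every $y'\in3B$. Multiply this by $\rho_u(y_0,y')^{-10}/S_u^B(y_0)$, which is comparable for all $y_0\in q$. Then integrate in $y'$ and sum over $q$.

For (5.7), let $S_s'=\int_{3B}\rho_s^{-10}dy'$, so that $R_s^6S_s^B=(S_s^B)^4/(S_s')^3$. Let $\kappa=s^{-2}|\Sigma\cap B(y,s)|$. Then $\kappa\lesssim s^6S^B_s\le R_s^6S_s^B$. Given $v>0$, split the integral in $S_u^B$ into the regions $\{d\ge s\}$, $\{d<s,\ \rho_u\le v\}$ and $\{d<s,\ \rho_u>v\}$. Using area monotonicity on the last region, we get
$$S_u^B\lesssim S_s^B+v^2S_u'+\kappa v^{-6}.$$
Optimizing in $v$ gives $(S_u^B)^4\lesssim(S_s^B)^4+\kappa\,(S_u')^3$. Since $S_u'\ge S_s'$, (5.7) follows.

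**Estimate of $\mathcal E_3$.** By Hölder's inequality and the definition of $R_s$,
$$\int_{B\cap Z_u}\mathbb E_s^B[H_B]\,dy\le\Big(\int_B\mathbb E_s^B[H_B^4\rho^6]\,\frac{R_u^6}{R_s^6}\,dy\Big)^{1/4}\Big(\int_{Z_u}R_u^{-2}dy\Big)^{3/4}.$$
By (5.7) and (2.1), the first integral on the right is at most
$$C\int_{3B}H_B(y')^4\int_B\frac{\rho_u(y,y')^{-2}}{S_u^B(y)}\,dy\,dy'\lesssim u^5\delta\int_{3B}H_B^4.$$
Put $\mathsf b_B(u)=\mu_BW_B\int_{2B}\mathbb E^B_u[\vartheta^4/\rho^2]\,dy$. With (5.6), we conclude that
$$\frac{\mu_BW_B}{\delta u}\int_{B\cap Z_u}\mathbb E_s^B[H_B]\,dy\lesssim(u/\delta)^{1/4}\,\mathsf a_B^{1/4}\,\mathsf b_B(u)^{3/4}.$$
The term with $\vartheta^4/s$ obeys the same bound with $u=u_1\approx s$. This follows in the same way from $H_B\vartheta^4\lesssim(H_B^4\rho^6)^{1/4}(\vartheta^4\rho^{-2})^{3/4}$.

Since $\dot\ell\le9$, we have $W_B\lesssim(\delta/u)^{9\gamma}W_u$ on $2B$. So Lemma 4(2) gives
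$$\mathsf b_B(u)\lesssim L\,(\delta/u)^{9\gamma}\int_u^{2u}\!\int_{2B}WD\,dy\,\frac{dr}r.$$
Thus $\sum_B\mathsf b_B(2^{-j}\delta)\lesssim L\,2^{9\gamma j}\mathcal D$. For $u=2^{-j}\delta$, the integration in $s$ gives a factor at most $j$. By Hölder's inequality and Lemma 4(3),
$$\mathcal E_3\lesssim L\,\mathcal D\sum_{2^{-j}\le\sigma}j\,2^{-j(1/4-9\gamma)}\lesssim L\sigma^{1/8}\mathcal D\lesssim\gamma\mathcal D.\tag{5.8}$$

### 5.6. The terms containing $U$

For a ball $B$ of type II we must estimate
$$\mathcal C_B=\int_{r_*}^\delta\!\int_{2B}\Theta^{\gamma-1}\,\mathcal T(U\psi,e)\,dx\frac{dr}r.$$
Here we integrate in $x$ first, and use the parameter $N$.

Fix $y'\in3B$ and let $n=\nu_{y'}$. Define $\alpha$ and $t$ as before, and put $\xi(x,r)=\alpha+\delta+\delta|\nabla\lambda_r(x)|$. We have
$$|T(e,\nu)-T(n,\nu)|\lesssim\alpha(\alpha+t).\tag{5.9}$$
Replacing $e$ by $n$ turns $\mathcal C_B$ into $\mathcal T(U\Psi,n)$, where $\Psi(y)=\iint\Theta^{\gamma-1}\psi\,dx\,dr/r$. Clearly
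$$|\Psi|+\delta|\nabla\Psi|\le C_0\,\delta^{-1}\int dm_B.$$

The components of $\Psi$ orthogonal to $n$ are smaller. Let $u\perp n$ be a constant unit field. By the first variation of distance, the function $u\cdot\bar\nabla_x(d^2/2)+u\cdot\bar\nabla_y(d^2/2)$ is $O(\delta^3)$, and its $y$-gradient is $O(\delta^2)$. Also $|u\cdot\nu_x|\le\alpha$. Hence
$$\psi\cdot u=-u\cdot\nabla_xK^\delta+O\big((\alpha+\delta^2)\,r^6\delta^{-9}\big),$$
and the same holds after applying $\delta\nabla_y$ to both main terms. Integrating by parts in $x$, using minimality, gives
$$|\Psi\cdot u|+\delta|\nabla(\Psi\cdot u)|\lesssim\delta^{-1}\int\xi\,dm_B.$$

The component of $\Psi$ along $n$ is paired with $T(n,\nu)n$, and
$$|T(n,\nu)n|=\tfrac12(1-t^2)^Nt^3\le N^{-1/2}t^2.$$
Combining these bounds with (5.9) and $|T(n,\nu)|\lesssim t^2$, we obtain
$$|\mathcal C_B|\le\frac1\delta\iint_B\tilde U\,\big(C_0N^{-1/2}t^2+Ct\xi+C\xi^2\big)\,dy\,dm_B.$$
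Now use Young's inequality and $t\le\theta(x,y)+\alpha+C_0\delta$:
$$|\mathcal C_B|\le\frac1\delta\iint_B\tilde U\,\big(C_0N^{-1/2}(\theta(x,y)+\delta)^2+C\xi^2\big)\,dy\,dm_B.\tag{5.10}$$

For the $\xi^2$ term, apply (4.7) and average over $y'\in3B$. Since $\alpha\lesssim\theta(x,y')+\delta$, the result is at most
$$C\gamma\Big(\delta^{-2}\iint_{3B}(\theta(x,y')+\delta)^2dy'\,dm_B+|3B|\int|\nabla\lambda|^2dm_B\Big).$$
This sums to $O(\gamma\mathcal D)$. Indeed, Lemma 4(4) handles the first part. For the second, use $|\nabla\lambda|^2\lesssim D$ and $\sum_B|3B|\,dm_B\lesssim W\,dx\,dr/r$.

For the other term in (5.10), use (4.6). The part $C_0/\delta$ of $\tilde U$ contributes at most $C_0N^{-1/2}\mathcal D$ in total, by Lemma 4(4). By Lemma 5, (4.3) and (4.1), the part $C_0V_B$ contributes at most
$$C\sum_{\text{type II}}\frac{\mu_BW_B}\delta\int_BH_B^2V_B\lesssim\mathcal D^{1/2}\Big(\sum_{\text{type II}}W_B\int_B\mu_BV_B^2\Big)^{1/2}\lesssim\mathcal D^{1/2}\big(\gamma^2\cdot\gamma^{-1}\cdot\gamma\mathcal D\big)^{1/2}.$$
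Hence
$$\sum_{\text{type II}}|\mathcal C_B|\le(C_0N^{-1/2}+C\gamma)\,\mathcal D.\tag{5.11}$$

Adding (5.4), (5.5), (5.8), (5.11) and the errors $O(\gamma^{3/4}\mathcal D)$ proves Proposition 3. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** Choose $N$ large and then $\gamma$ small, both depending only on $M$, so that Proposition 3 bounds the term $C_0|\mathcal H|$ in Proposition 2 by $\mathcal D/2$. Since $\mathcal D$ is finite, this term can be absorbed. Then (2.6) gives
$$|\Sigma|^{1+\gamma}\lesssim\gamma\mathcal D\lesssim\int(1+|\mathrm{II}|^2).$$
The Gauss equation and Gauss–Bonnet give $\int|\mathrm{II}|^2\le4\pi b_1+C|\Sigma|$. So $|\Sigma|^{1+\gamma}\le C(b_1+|\Sigma|)$, which implies the second inequality. Undoing the rescaling of $M$ changes only the constants. ∎

**Proof of Theorem B.** Let $v(r)$ be the area of an intrinsic ball of radius $r\le1$ in $\Sigma$. The divergence theorem applied to $X$ gives $(2-r^2/50)\,v\le rv'$, so $v(r)\gtrsim r^2$. Hence a maximal intrinsically $r$-separated subset of $\Sigma$ has $n\lesssim|\Sigma|/r^2$ points.

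Form a graph $\mathcal G$ on these points by joining each pair at intrinsic distance at most $3r$ by one minimizing geodesic. Cut any closed curve into arcs of length at most $r$, and join their endpoints to nearest vertices. This shows that the curve is homologous to a cycle of $\mathcal G$ plus loops of length at most $6r$.

Next we use the greedy construction of [ADDJS]. Build a subgraph $\mathcal G'$ by adding the edges of $\mathcal G$ one at a time, omitting any edge that would close a cycle with at most $2+2\log_2n$ edges. A graph with $n$ vertices and at least $2n$ edges has a subgraph of minimum degree at least three, and so contains such a cycle. Thus $\mathcal G'$ has fewer than $2n$ edges.

Each omitted edge can be replaced by a path in $\mathcal G'$, at the cost of a loop of length at most $6r(1+\log_2n)$. Therefore the loops of at most this length span a subspace of $H_1(\Sigma;\mathbb Z_2)$ of codimension less than $2n$.

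Let $\varepsilon_0=\gamma/(3+3\gamma)$ and $r=b_1^{-\varepsilon_0}$. By Theorem A, $|\Sigma|\le Cb_1^{1-3\varepsilon_0}$, so $n\le Cb_1^{1-\varepsilon_0}$. Hence the loops of length at most $Cb_1^{-\varepsilon_0}\log b_1$ span a subspace of codimension at most $Cb_1^{1-\varepsilon_0}$. The theorem follows for any $\varepsilon<\varepsilon_0$. ∎
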